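\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Self-similar coarsening for the Allen--Cahn eq. in 1D]{Self-similar coarsening for the Allen--Cahn equation\\ with random initial data\\ in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Allen--Cahn equation on the real line, started from a small symmetric random perturbation of the unstable state.
It has been predicted since the 1980s that the transition layers form a statistically self-similar pattern on the length scale $\log t$, with a law that does not depend on the initial noise.
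We prove this prediction: the rescaled zero set converges to an explicit stationary renewal process.
We also obtain the asymptotics of the energy density with its exact constant.
The diffusion coefficient is fixed, and the initial datum is not assumed to have a layered structure.
\end{abstract}

\maketitle

\section{Introduction}
The aim of this paper is to describe, as $t\to\infty$, the solution to the \emph{Allen--Cahn equation}
\begin{equation}\label{eq:AC}
	u_t=u_{xx}+f(u),\qquad f(u):=\frac{A^2}{2}u(1-u^2),\qquad x\in\R,\ t>0,
\end{equation}
with the random initial datum
\begin{equation}\label{eq:initial}
	u(k,0)=\xi_k,\qquad u(\cdot,0)\ \text{ affine on }[k,k+1],\qquad k\in\Z.
\end{equation}
Here $A>0$ is arbitrary and fixed, and $f=-F'$ with $F(u)=\frac{A^2}{8}(1-u^2)^2$.
Up to a change of the time unit, $u_t=\e^2u_{xx}+u-u^3$ is the case $A=\sqrt2/\e$.
We assume that
\begin{equation}\label{eq:ass}
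	\begin{gathered}
	\text{the $\xi_k$ are independent and have a common even, bounded density,}\\
	|\xi_k|\leq a_0,\qquad\text{where}\quad 4a_0<A(1-a_0^2).
	\end{gathered}
\end{equation}
For example, $a_0=0.3$ is allowed when $A=\sqrt2$.
Such data model a quench from the disordered state $u=0$.

We first recall the problem and what is known about it, and then the idea on which our proof rests.

\subsection{Metastability and coarsening}
Solutions to \eqref{eq:AC} develop domains where $u\approx\pm1$, separated by transition layers.
Carr and Pego \cite{CP89} and Fusco and Hale \cite{FH} showed that layers at $h_1<h_2<\cdots$ move according to
\begin{equation}\label{eq:ODE}
	h_j'\approx\text{const}\cdot\bigl(e^{-A(h_{j+1}-h_j)}-e^{-A(h_j-h_{j-1})}\bigr).
\end{equation}
The generation and annihilation of finitely many layers are treated in \cite{Chen}, and energy methods are developed in \cite{BK,OR}.
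By \eqref{eq:ODE}, a domain of length $s$ lives for a time of order $T(s)$, so the natural length at time $t$ is $L(t)$, where
\begin{equation*}
	T(s):=e^{As},\qquad L(t):=A^{-1}\log t.
\end{equation*}
This suggests a reduced model, in which the shortest domain is repeatedly merged with its two neighbors.
Its self-similar distribution of lengths was found by Nagai and Kawasaki \cite{NK} and studied in \cite{CP92,BDG}.
The claim that this distribution describes \eqref{eq:AC} is a standard instance of the \emph{dynamic scaling hypothesis} of phase ordering \cite{Bray}.

The rigorous results are of two kinds.
For the reduced model with \emph{independent} lengths, convergence to the self-similar distribution was proved by Gallay and Mielke \cite{GM}; see \cite{MNP,FMRT} for related coalescence processes.
For the equation, Eckmann and Rougemont \cite{ER} controlled the motion and the collapse of infinitely many well separated layers, and Gallay and Slijep\v{c}evi\'c \cite{GS} proved that bounded solutions are locally close to equilibria most of the time.
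The work of Hairer, L\^e and Rosati \cite{HLR} on small random data concerns the formation of the interfaces and their motion by mean curvature.
To our knowledge, the scaling limit of \eqref{eq:AC} as $t\to\infty$ has not been established for any random initial datum.

There are two obstacles.
The lengths produced by the equation are not independent.
Moreover, the reduced model is wrong whenever two adjacent domains have nearly the same length, which happens at every scale.
The reduced dynamics amplifies a small density of errors (compare the growth of a small bias found in \cite{BD}), so one cannot expect a coupling with the reduced model that is valid for all times.

\subsection{The mass direction}
Our main tool has a counterpart in the analysis by Folino \cite{Fol} of the mass conserving Allen--Cahn equation and its hyperbolic variants.
There, the solution is confined to a \emph{slow channel} around the manifold of layered states, and the tangent space of this manifold is split into the directions that preserve $\int u$ and one further direction.
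Along the latter, which we call the \emph{mass direction}, the layer $h_j$ moves by $(-1)^j$, so that all the domains of one sign expand.
In \cite{Fol} this direction is removed by a choice of tangent vectors, and a forcing that is constant in space is shown to produce a drift along it.

We consider an equation without conservation, and we use the mass direction as our main tool.
Moving along it raises the solution, so a small displacement absorbs small errors through the comparison principle.
It is realized by shifting all the $\xi_k$, which hardly changes their law in a finite window.
Finally, the flow expands it at each layer exponentially in the distance traveled by that layer.
The last two facts together show that a surviving layer has hardly moved, however complicated the collisions around it have been.
This gives a slow channel that remains valid through all annihilations.

Section \ref{sec:main} contains the statement and the strategy of the proof.
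In Section \ref{sec:coord} we introduce suitable coordinates and prove the expansion estimate.
Section \ref{sec:slow} is devoted to the slow channel and Section \ref{sec:loc} to the range of dependence of the solution.
In Section \ref{sec:layer} we derive the layer dynamics and identify its limit.

\section{Main results}\label{sec:main}
\subsection{The scaling limit}
Let $\rho_*$ be the probability measure on $[1,\infty)$ defined by
\begin{equation}\label{eq:rho}
	\int e^{-\lambda l}\,\rho_*(dl)=\tanh\Bigl(\frac12\int_1^\infty e^{-\lambda l}\,\frac{dl}{l}\Bigr),\qquad\lambda>0.
\end{equation}
Letting $\lambda\to0$, one sees that its mean is $2e^{\gamma_E}\approx3.56$, where $\gamma_E$ is Euler's constant.
Let $Z_*$ be the stationary renewal process with spacing law $\rho_*$.
Let $\Sigma_*:\R\to\{\pm1\}$ be the function that changes sign at the points of $Z_*$, with $\Sigma_*(0)$ an independent fair sign.

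\begin{thm}\label{thm:main}
Let $A>0$, assume \eqref{eq:ass}, and let $u$ solve \eqref{eq:AC}-\eqref{eq:initial}.
Then the following hold as $t\to\infty$.
\begin{itemize}
\item[(i)] The function $y\mapsto u(L(t)y,t)$ converges in law to $\Sigma_*$, in $L^1_{\rm loc}(\R)$ and in the sense of finite dimensional distributions.
Its zero set converges in law to $Z_*$ as a point process.
\item[(ii)] The mean energy density satisfies
\begin{equation}\label{eq:energy}
	\EE\int_0^1\Bigl[\frac12u_x^2+F(u)\Bigr](x,t)\,dx=\frac{A^2}{3e^{\gamma_E}}\,\frac{1+o(1)}{\log t}.
\end{equation}
\end{itemize}
\end{thm}

Thus the lengths of the domains become independent, and their law forgets the law of the noise.
By the ergodic theorem, the left hand side of \eqref{eq:energy} is also the almost sure spatial average of the energy.

\begin{rem}
The symmetry in \eqref{eq:ass} is essential to the problem, since a bias is expected to grow until one phase prevails \cite{BD}.
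The bound on $a_0$ gives the gradient inequality \eqref{eq:modica} below.
We do not treat larger amplitudes or other potentials, and we do not obtain a rate of convergence.
\end{rem}

\subsection{Strategy of the proof}
Proposition \ref{prop:slow} shows that the layers present at time $T(s)$ are almost $s$ apart and have moved by at most a power of a logarithm.
With this information we prove that the solution at time $T(s)$ essentially depends on the noise within distance $s^{1+o(1)}$ (Proposition \ref{prop:loc}).
Consequently, adjacent domains of nearly equal length are rare, and the equation follows the reduced model from the scale $\ell^{0.9}$ to the scale $\ell$ (Proposition \ref{prop:red}).
Little is known about the configuration at the scale $\ell^{0.9}$ beyond the fact that it is a symmetric, increasing and local function of the noise.
Proposition \ref{prop:limit} shows that this suffices to identify the limit.

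Besides the comparison principle and interior parabolic estimates, we use three classical facts.
Increasing events of independent variables are positively correlated (Harris' inequality \cite{Har}).
The number of zeros of a solution to \eqref{eq:AC} in an interval does not increase as long as the solution does not vanish at the end points (Sturm's theorem \cite{Ang}).
A stationary point process of intensity $\kappa$ is recovered from its Palm expectation $\EE^0$ by
\begin{equation}\label{eq:palm}
	\EE\,\Phi(Z)=\kappa\,\EE^0\int_0^{z^+}\Phi(Z-y)\,dy,
\end{equation}
where $z^+$ is the first positive point \cite{Kal}.

The letters $C,c$ denote positive constants that may depend on $A$ and on the law of $\xi_0$.
A quantity is \emph{negligible} in $n$ if it is $O(n^{-M})$ for every $M$.

\section{The distance coordinate and the mass direction}\label{sec:coord}
\subsection{Preliminaries}
Let $q(y):=\tanh(Ay/2)$ be the standing wave and set $g:=Aq$.
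As in \cite{Ilm}, we write $u=q(v)$, so that $v$ plays the role of a signed distance to the layers.
Then $q'(v)=\frac A2(1-u^2)$ and
\begin{equation}\label{eq:v}
	v_t=v_{xx}+g(v)\,p,\qquad p:=1-v_x^2.
\end{equation}
The linearization of \eqref{eq:v} is
\begin{equation}\label{eq:lin}
	\D\zeta=g'(v)\,p\,\zeta,\qquad \D:=\partial_t-\partial_x^2+2g(v)v_x\partial_x,
\end{equation}
and it is solved by $v_x$ and $v_t$.
By the maximum principle, Modica's inequality \cite{Mod}
\begin{equation}\label{eq:modica}
	|v_x|\leq1
\end{equation}
is preserved in time.
It holds strictly at $t=0$ by \eqref{eq:ass}, and \emph{all solutions considered below satisfy \eqref{eq:modica}}.
In particular $|v_t|+|v_{xx}|\leq C$ for $t\geq1$.

In these coordinates the mass direction is $v\mapsto v+\delta$.
Since $g$ is increasing and $p\geq0$, the function $v+\delta$ is a subsolution for $\delta\geq0$.

For an interval $I$ with integer end points, let $u^{I,\pm}=q(v^{I,\pm})$ be the solutions with data $v(\pi x,0)\pm|x-\pi x|$, where $\pi$ is the projection onto $I$.
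They are increasing functions of $(\xi_k)_{k\in I}$.
Every solution whose datum agrees with \eqref{eq:initial} on $I$ lies between them.
We write $u^{n,\pm}$ when $I=[-n,n]$, and we note that $-u^{n,-}$ has the same law as $u^{n,+}$.
Comparison with standing waves gives $v^{n,+}\geq|x|-n-C$ for all times.
Also, $u^{n,+}$ has energy at most $Cn$, so $\int_0^\infty\|u_t^{n,+}\|^2_{L^2}\,dt\leq Cn$.

We need two elementary estimates.
First, if a subsolution $\underline u$ and a solution $\bar u$ with values in $[-1,1]$ are initially ordered on $[-R,R]$, then
\begin{equation}\label{eq:cone}
	\underline u\leq\bar u+4e^{Ct-R}\cosh x.
\end{equation}
Second, if $G$ is an increasing function of $\xi_k$ and $|G|\leq1$, the bound on the density gives
\begin{equation}\label{eq:russo}
	\EE\,[G(\xi_k+\delta)-G(\xi_k)]\leq C\delta,\qquad \EE\,\partial_{\xi_k}G\leq C.
\end{equation}
The response to a shift of the noise is
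\begin{equation*}
	\zeta:=\sum_k\partial_{\xi_k}v,\qquad z:=\sum_k\partial_{\xi_k}u=q'(v)\zeta.
\end{equation*}
The function $\zeta$ solves \eqref{eq:lin}, and $\zeta\geq2/A$ because this is true initially.
By \eqref{eq:russo} and the bound $\partial_{\xi_k}u\leq Ce^{Ct-|x-k|}$,
\begin{equation}\label{eq:Ez}
	\EE z(x,t)\leq Cn\quad\text{for }u^{n,+},\qquad\qquad \EE z(x,t)\leq C(1+t)\quad\text{for }u.
\end{equation}

The next lemma says that a domain of length $l$ persists for a time of order $T(l)$.
The same statement holds for $-v$.

\begin{lem}\label{lem:persist}
There exist $h_0>C_0>0$ and $c_0>0$ with the following property.
If $a\leq b$ and $v(\cdot,t_0)\geq h\geq h_0$ on $[a,b]$, then
\begin{equation*}
	v(x,t)\geq h-C_0+\min\{x-a,\ b-x,\ A(t-t_0)/2\}
\end{equation*}
for $x\in[a,b]$ and $0\leq t-t_0\leq c_0T(b-a+2h)$.
\end{lem}
\begin{proof}
Let $t_0=0$.
The function $y=e^{-Av}$ solves
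\begin{equation*}
	y_t-y_{xx}+A^2y=\frac{2(A^2y^2-y_x^2)}{1+y}.
\end{equation*}
Set $Y_-=e^{-A(h+x-a)}$, $Y_+=e^{-A(h+b-x)}$, $\alpha=Y_-Y_+=1/T(b-a+2h)$, and
\begin{equation*}
	\bar y=k(t)(Y_-+Y_+)+\eta(t),\qquad \eta=e^{-Ah-A^2t/2}+64\alpha,\qquad k=\exp\Bigl(4A^2\int_0^t\eta\Bigr).
\end{equation*}
If $h_0$ is large and $c_0$ is small, then $k\leq2$ and $\eta\leq1/4$ in the given time interval.
We have
\begin{equation*}
	A^2\bar y^2-\bar y_x^2=A^2\bigl[4k^2\alpha+2k\eta(Y_-+Y_+)+\eta^2\bigr],\qquad \eta'+\tfrac12A^2\eta=32A^2\alpha,
\end{equation*}
so $\bar y$ is a supersolution.
By \eqref{eq:modica}, $y\leq\bar y$ at $t=0$.
The comparison principle, applied to $u=(1-y)/(1+y)$, gives $y\leq\bar y$, and the claim follows with $C_0=A^{-1}\log69$.
\end{proof}

\subsection{Expansion along the mass direction}
If the layers in \eqref{eq:ODE} are displaced by $(-1)^j\zeta_j$ with $\zeta_j>0$, the linearized system gives $\zeta_j'\geq A|h_j'|\zeta_j$.
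We now prove a version of this inequality for the equation itself.
No assumption is made on the configuration of the layers.

\begin{prop}\label{prop:expand}
Consider $u^{n,+}$ with $n$ large.
If $1\leq t_1\leq t_2$ and $|v(x_0,t_2)|\leq1$, then
\begin{equation*}
	z(x_0,t_2)\geq c\exp\bigl(c\,|v(x_0,t_1)|/\log n\bigr).
\end{equation*}
\end{prop}
\begin{proof}
By reflection we may assume $v_x(x_0,t_2)\geq0$.
We construct a subsolution to \eqref{eq:lin}, using repeatedly that $\D v=g(1+v_x^2)$.

\emph{Step 1: a bound on $v_t$.}
For $\Lambda:=\cosh(Av/2)=(1-u^2)^{-1/2}$ one has
\begin{equation}\label{eq:Lambda}
	\D\Lambda=\Bigl[\frac{A^2}2u^2(1+v_x^2)-\frac{A^2}4v_x^2\Bigr]\Lambda\geq\frac{A^2}4(\Lambda-2).
\end{equation}
Let $\kappa=A^2/20$ and
\begin{equation*}
	N(t):=C_1\Bigl(e^{-\kappa t}+\int_0^te^{-\kappa(t-t')}\|u_t(t')\|_{L^2}^2\,dt'\Bigr).
\end{equation*}
Then $N'\geq-\kappa N$ and $\sup N+\int_0^\infty N\leq Cn$.
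We claim that, for $C_1$ large,
\begin{equation}\label{eq:vt}
	v_t^2\leq N\Lambda^{1/2},\qquad t\geq1.
\end{equation}
This holds at $t=1$.
It holds where $\Lambda\leq10$, because $\|u_t(t)\|^2_{L^\infty}\leq C\int_{t-1}^t\|u_t\|_{L^2}^2$.
Where $\Lambda\geq10$, \eqref{eq:lin} and \eqref{eq:Lambda} give
\begin{equation*}
	\D(v_t^2)\leq2g'v_t^2\leq\frac{A^2}{100}v_t^2,\qquad \D(N\Lambda^{1/2})\geq\frac{A^2}{20}N\Lambda^{1/2}.
\end{equation*}
The maximum principle yields \eqref{eq:vt}.

\emph{Step 2: two correctors.}
We work in $\Omega:=\{t\geq t_1,\ v_x>-1/2\}$, and we set
\begin{equation*}
	b:=1-v_x,\qquad G:=g'p+v_{xx}^2.
\end{equation*}
In $\Omega$ we have $0\leq b\leq\min\{3/2,2p\}$.
Choose $D=C\log n$ so that $\Lambda^{1/2}\geq n$ for $|v|\geq D$.

Let $\chi(v)=1/\cosh(v/D)$, $\Psi(v)=\int_0^vq\chi$ and $\Gamma_1:=\Psi(v)b^2$.
Then $0\leq\Psi\leq CD$ and $\Psi''\leq q'$, so $\D\Psi\geq A\chi-3q'$.
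Also $\D(b^2)\geq-3G$.
The cross term $4\Psi'v_xbv_{xx}$ in $\D\Gamma_1$ is at least $-\frac A2\chi b^2-Cv_{xx}^2$.
Hence
\begin{equation}\label{eq:G1}
	\D\Gamma_1\geq\frac A2\chi b^2-CDG,\qquad (\partial_x\Gamma_1)^2\leq C\chi b^2+CD^2G.
\end{equation}

Next, let
\begin{equation*}
	\nu(t):=\frac{N(t)+e^{-\kappa(t-t_1)}}{n},\qquad Y:=\nu\Lambda,\qquad \Gamma_2:=\log(1+Y)+A^2\int_{t_1}^t\nu.
\end{equation*}
We have $\sup\nu+\int_{t_1}^\infty\nu\leq C$, and $\D Y\geq\frac{A^2}5Y-\frac{A^2}2\nu$ by \eqref{eq:Lambda}.
Therefore
\begin{equation}\label{eq:G2}
	\D\Gamma_2\geq\frac{A^2}5\frac Y{1+Y},\qquad(\partial_x\Gamma_2)^2\leq C\frac Y{1+Y}.
\end{equation}

Set $B:=\chi b^2+Y/(1+Y)$.
For $|v|\leq D$ we have $b^2\leq2\chi b^2$.
For $|v|\geq D$, \eqref{eq:v} and \eqref{eq:vt} give $b^2\leq4p^2\leq C(v_t^2+v_{xx}^2)\leq C(Y+G)$.
Since $b$ is bounded,
\begin{equation}\label{eq:b2}
	b^2\leq C(B+G)\qquad\text{in }\Omega.
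\end{equation}

\emph{Step 3: the subsolution.}
The function $x-v$ is constant on an increasing standing wave.
In general $\partial_x(x-v)=b$ and $\D(x-v)=-gb^2$.
Thus $\omega:=(1+(x-v-x_0)^2)^{1/2}$ satisfies $|\omega_x|\leq b$ and $|\D\omega|\leq Cb^2$.
Define
\begin{equation*}
	\Theta:=-\e\bigl[\omega+C_2(\Gamma_1+\Gamma_2)\bigr],\qquad \e:=c_2/D.
\end{equation*}
If $C_2$ is large, \eqref{eq:G1}-\eqref{eq:b2} give
\begin{equation*}
	\D\Theta\leq-\e B+C\e DG,\qquad\Theta_x^2\leq C\e^2(B+D^2G).
\end{equation*}
We then fix $c_2$ so small that $\D\Theta+6\Theta_x^2\leq G/36$ in $\Omega$.

Let $\zeta_*:=(v_x+\frac12)_+^{5/4}e^\Theta$ and $\beta:=v_{xx}/(v_x+\frac12)$.
In $\Omega$,
\begin{align*}
	\frac{\D\zeta_*}{\zeta_*}&=\frac54\,\frac{v_x}{v_x+\frac12}\,g'p-\frac5{16}\beta^2-\frac52\beta\Theta_x+\D\Theta-\Theta_x^2\\
	&\leq\frac56g'p-\frac1{16}\beta^2+\D\Theta+6\Theta_x^2\leq g'p,
\end{align*}
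because $\beta^2\geq\frac49v_{xx}^2$.
The function $\zeta_*$ is bounded and continuous, and it vanishes outside $\Omega$.
Since $\zeta\geq2/A$, comparison gives
\begin{equation*}
	\zeta(x_0,t_2)\geq\frac2A\,\frac{\zeta_*(x_0,t_2)}{\sup\zeta_*(\cdot,t_1)}.
\end{equation*}
At $(x_0,t_2)$ the functions $\omega,\Gamma_1,\Gamma_2$ are bounded by $C$, so the numerator is at least $c$.
At time $t_1$ we have $\Gamma_2\geq A|v|/2-\log(2n)$.
Taking $C_2\geq4/A$ and using \eqref{eq:modica}, we get
\begin{equation*}
	-\Theta/\e\geq|x-x_0|+|v(x,t_1)|-CD\geq|v(x_0,t_1)|-CD.
\end{equation*}
This bounds the denominator.
Finally, $z\geq q'(1)\zeta$ at $(x_0,t_2)$.
\end{proof}

\section{The slow channel}\label{sec:slow}
We now describe the solution at a sequence of deterministic times, one for each integer scale.
We write $Z(t)$ for the zero set at time $t$ and we set $w:=(\log n)^4$.

\begin{prop}\label{prop:slow}
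For $n$ large and each integer $s\in[2w,n]$ there is a deterministic time $t_n(s)\in[T(s),T(s+1)]$ with the following property.
Outside an event of probability negligible in $n$, both $u^{n,+}$ and $u^{n,-}$ satisfy, for all such $s$ and $t=t_n(s)$:
\begin{itemize}
\item[(R1)] $|v_x|\geq1-n^{-2}$ wherever $|v|\leq(s-w)/2$; in particular, the zeros are simple and at least $s-w$ apart;
\item[(R2)] $|v(x,t)|\geq\min\{\operatorname{dist}(x,Z(t)),n\}-C$ for all $x$;
\item[(R3)] $|v(x,t')|\leq w$ for all $x\in Z(t)$ and $t'\in[1,t]$.
\end{itemize}
\end{prop}
\begin{proof}
By symmetry we only consider $u^{n,+}$.
Let
\begin{equation*}
	\mathsf e:=F(u)+\tfrac12u_x^2,\qquad P:=F(u)-\tfrac12u_x^2=\tfrac12q'(v)^2p\geq0.
\end{equation*}
Since $P_x=-u_xu_t$, we have $\mathsf e_t=-P_{xx}-u_t^2$.
Multiplying by $x^2/2$ and integrating, we obtain $\int_0^\infty\!\int_\R P\,dx\,dt\leq Cn^3$.
Hence there is $t=t_n(s)\in[T(s),T(s+1)]$ such that $\EE\int_\R P\,dx\leq Cn^3/T(s)$ at both times $t$ and $t-n^2$.
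By Markov's inequality and \eqref{eq:Ez}, outside a negligible event we have, at both times,
\begin{equation}\label{eq:markov}
	\int_\R P\,dx\leq e^{(\log n)^2}/T(s),\qquad\int_{-2n}^{2n}z\,dx\leq e^{(\log n)^2}.
\end{equation}

Since $P\geq ce^{-2A|v|}p$, the integral of $p$ over $\{|v|\leq s/2-w/4\}$ is negligible.
Together with $|p_x|\leq C$, this gives (R1) at both times.

In particular, at time $t-n^2$ we have $|v|\geq h_0$ at distance at least $2h_0$ from the zeros.
Lemma \ref{lem:persist}, applied in each domain, gives
\begin{equation*}
	|v(x,t)|\geq\min\{\operatorname{dist}(x,Z(t-n^2)),n\}-C.
\end{equation*}
It also shows that every point of $Z(t-n^2)$ is within $2h_0$ of $Z(t)$.
This proves (R2).

Finally, if $x_0\in Z(t)$, we apply Proposition \ref{prop:expand} at all points of $[x_0-1,x_0+1]$.
By \eqref{eq:markov}, $|v(x_0,t')|\leq C(\log n)^3$, which gives (R3).
\end{proof}

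We also need long domains for the solution with datum \eqref{eq:initial} on the whole line.

\begin{lem}\label{lem:long}
For every $K\geq1$, $\ \liminf_{t\to\infty}\PP\bigl(v(0,t)\geq KL(t)\bigr)>0$.
\end{lem}
\begin{proof}
Write $\langle\cdot\rangle=\EE\int_0^1\cdot\,dx$.
By stationarity under integer shifts, $\langle\mathsf e\rangle'=-\langle u_t^2\rangle$.
The function $\psi:=\log(A\zeta/2)\geq0$ satisfies $\D\psi\geq g'p$.
Multiplying by $q'(v)^2$, we find
\begin{equation*}
	(q'^2\psi)_t\geq(q'^2\psi_x)_x+Aq'^3p-C|u_t|\,q'\psi.
\end{equation*}
Now $q'\psi\leq C(1+\log_+z)$, so $\langle(q'\psi)^2\rangle\leq C\log^2(2+t)$ by \eqref{eq:Ez} and Jensen's inequality.
Averaging and using the Cauchy--Schwarz inequality, we obtain $\int_1^t\langle q'^3p\rangle\leq C\sqrt t\log t$ for large $t$.
Thus $\langle q'^3p\rangle\leq t^{-0.4}$ at some time $t'\in[t/4,t/2]$.

Let $h=L(t)/20$, so that $q'^3\geq ct^{-0.15}$ for $|v|\leq h+1$.
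Since $|p_x|\leq C$, with probability tending to one we have $|v_x(\cdot,t')|\geq1/2$ at all points of $[0,h/2]$ where $|v|\leq h$.
If $|v|\leq h/100$ somewhere in $[0,h/2]$, then $|v|\leq h$ on the whole interval.
So, on the above event, the set $\{|v|\leq h/100\}\cap[0,h/2]$ is an interval of length at most $h/25$.
By stationarity and symmetry,
\begin{equation*}
	\PP\bigl(v(k,t')>h/100\bigr)\geq0.4,\qquad k\in\Z.
\end{equation*}
We apply Harris' inequality at $O(K)$ integers spaced $\lfloor h/100\rfloor$ apart.
By \eqref{eq:modica}, with probability bounded away from zero, $v(\cdot,t')\geq h/200$ for $|x|\leq KL(t)$.
Lemma \ref{lem:persist} concludes the proof.
\end{proof}

\section{The range of dependence}\label{sec:loc}
For an integer $R$, define
\begin{equation*}
	\mathcal E(R,s):=\sup_{t\leq T(s)}\PP\Bigl(\,\sup_{|x|\leq R/8}(u^{R,+}-u^{R,-})(x,t)\geq1/R\Bigr).
\end{equation*}
By \eqref{eq:cone}, $\mathcal E(R,s)=0$ when $R$ is large and $T(s)\leq\sqrt R$.
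In this section we reduce this exponential range to an almost linear one.

\begin{prop}\label{prop:loc}
For every $\gamma\in(0,1)$,
\begin{equation}\label{eq:loc}
	\mathcal E(R,R^\gamma)\ \text{ is negligible in }R.
\end{equation}
\end{prop}

\subsection{Shields}
Long domains block the influence of distant noise.
Fix $M\geq5$ and let $\delta:=R^{-M}$.
An \emph{$M$-shield up to time $t_k$} consists of times
\begin{equation*}
	R^{1/4}=t_0<t_1<\dots<t_k\leq T(R),\qquad t_{i+1}\leq t_i^2/\delta,
\end{equation*}
and of points $m_i^\pm$, $0\leq i<k$, with $\pm m_i^\pm\in[R/4,R/2]$, such that
\begin{align}
	|v^{R,+}(m_i^\pm,t_i)|&\geq\tfrac12L(t_{i+1})+L(1/\delta), && i\geq0,\label{eq:gate}\\
	|m_{i-1}^\pm|-|m_i^\pm|&\geq L(t_{i+1}), && i\geq1.\label{eq:spacing}
\end{align}

\begin{lem}\label{lem:shield}
For $R$ large,
\begin{equation*}
	\mathcal E(R,s)\leq\PP\bigl(\text{there is no $M$-shield up to a time $\geq T(s)$}\bigr)+CR^{4-M}.
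\end{equation*}
\end{lem}
\begin{proof}
Write $u=q(v)$ for $u^{R,+}$.
Let $\bar u$ be the solution $u^{R,-}$ built from the shifted noise $\xi_k+A\delta/2$.
It satisfies \eqref{eq:modica}, and $\bar u\geq q(v+\delta)$ on $[-R,R]$ at $t=0$.
We claim that, in the presence of a shield,
\begin{equation}\label{eq:shielded}
	\bar u\geq u-\delta\qquad\text{for }|x|\leq R/8,\ t\leq t_k.
\end{equation}
This proves the lemma.
Indeed, $\EE(\bar u-u^{R,-})(x,t)\leq CR\delta$ by \eqref{eq:russo}.
If the nonnegative Lipschitz function $\bar u-u^{R,-}$ reaches $1/(2R)$ in $[-R/8,R/8]$, its integral there is at least $cR^{-2}$, and Markov's inequality applies.

For $t\leq t_0$, \eqref{eq:shielded} follows from \eqref{eq:cone}.
For later times we use subsolutions in the manner of Fife and McLeod \cite{FM}, where an error that is constant in space is traded for a drift along the mass direction.
For constants $K'\gg K^2\gg1$, set
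\begin{gather*}
	\lambda_i:=\delta\,t_{i+1}^{-1/2},\qquad b_i(x):=e^{-A(x-m_i^-)}+e^{-A(m_i^+-x)},\\
	\eta_0(t):=K'\delta^2/t,\qquad d(t):=\delta-3A\int_{t_0}^t\eta_0,\qquad U:=q(v+d).
\end{gather*}
For $R$ large we have $0\leq d\leq\delta$ on $[t_0,t_k]$ and $\eta_0(t_i)\leq\lambda_i$.
We prove by induction that
\begin{equation}\label{eq:ind}
	\bar u\geq U-\lambda_ib_i-\eta_0\qquad\text{on }[m_i^-,m_i^+]\text{ at time }t_i.
\end{equation}
For $i=0$ this is again \eqref{eq:cone}.
Assume \eqref{eq:ind}, and consider $\underline u:=U-\eta$, with $\eta:=K\lambda_ib_i+\eta_0$, on $[m_i^-,m_i^+]\times[t_i,t_{i+1}]$.

By \eqref{eq:gate} and Lemma \ref{lem:persist} with $a=b$, we have $e^{-A|v(m_i^\pm,t)|}\leq C\lambda_i$ throughout this time interval.
By \eqref{eq:modica}, it follows that $q'(v+d)\,b_i\leq C\lambda_i$.
Since $f'(U)=-A^2+3Aq'(v+d)$,
\begin{align*}
	\underline u_t-\underline u_{xx}-f(\underline u)&\leq(d'+3A\eta)\,q'(v+d)-\eta_0'-A^2\eta_0+C\eta^2\\
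	&\leq CK^2\lambda_i^2-\tfrac12A^2\eta_0\leq0.
\end{align*}
Let $m$ be one of the end points.
If $v(m,t_i)<0$, then $U(m,t)\leq-1+C\lambda_i$, so $\underline u\leq-1$ at $m$.
If $v(m,t_i)>0$, then $1-\bar u(m,t_i)\leq5\lambda_i$ by \eqref{eq:ind}, and Lemma \ref{lem:persist} gives $1-\bar u(m,t)\leq C\lambda_i$.
These constants do not depend on $K$, so in both cases $\underline u\leq\bar u$ at $m$.

By comparison, $\underline u\leq\bar u$ in the rectangle, which gives \eqref{eq:shielded} on $[t_i,t_{i+1}]$.
By \eqref{eq:spacing}, $K\lambda_ib_i\leq\lambda_{i+1}b_{i+1}$, so \eqref{eq:ind} holds for $i+1$.
\end{proof}

\subsection{A polynomial range}
\begin{lem}\label{lem:poly}
There is $\gamma_0>0$ such that, for every $M$ and outside an event negligible in $R$, there is an $M$-shield up to time $T(R^{\gamma_0})$ with all $|m_i^\pm|\geq3R/8$.
In particular, \eqref{eq:loc} holds for $\gamma=\gamma_0$.
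\end{lem}
\begin{proof}
For every $K\geq3$ there is $c_K>0$ such that, for $s$ large and $R\geq8Ks$,
\begin{equation}\label{eq:certify}
	\mathcal E(R,s)\leq c_K\quad\Longrightarrow\quad\PP\bigl(v^{R,-}(0,T(s))\geq Ks\bigr)\geq c_K.
\end{equation}
Indeed, by Lemma \ref{lem:long} and \eqref{eq:modica}, with probability at least $2c_K$ we have $v\geq s$ on $[-Ks,Ks]$ at time $T(s)/2$.
Hence $v^{R,-}\geq h_0$ there with probability at least $c_K$, and Lemma \ref{lem:persist} applies.
Translates of the event in \eqref{eq:certify} to disjoint windows are independent.
Each of them gives the same lower bound for $v^{I,+}$, whenever $I$ contains the window.

Fix large integers $Q$ and $j_0$, and set $R_j:=Q^{j-j_0}\lceil T(2^{j_0})^2\rceil$.
We show by induction that $\mathcal E(R_j,2^j)\leq c_3$.
This is clear for $j=j_0$.
Assume it for the indices up to $j$, and let $R\geq R_{j+1}$.
As times of the shield we take $t_0=R^{1/4}$, followed by the numbers $T(2^i)\geq\delta^{-1/2}$, and we stop on reaching $T(2^{j+1})$.
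Then $t_1\leq1/\delta$, and only indices $i\geq j_0$ occur.

At time $t_0$, \eqref{eq:gate} requires at most the height $6ML(t_0)$.
We use \eqref{eq:certify} in about $\sqrt R$ windows of radius $\lceil\sqrt R\rceil$ inside $7R/16\leq|x|\leq R/2$.
Suitable points $m_0^\pm$ exist outside an event of probability $2\exp(-c(M)\sqrt R)$.

At time $T(2^i)$, \eqref{eq:gate} requires at most the height $3\cdot2^i$.
Going inward from $\pm7R/16$, we allot to the indices $i\leq j$ consecutive intervals of length $2^{i-j}R/32$.
We look for the points in the middle thirds of these intervals, which guarantees \eqref{eq:spacing}.
Each middle third contains at least $c(Q/2)^{j-i}R/R_j$ disjoint windows of radius $R_i$.
By \eqref{eq:certify}, the construction fails with probability at most
\begin{equation}\label{eq:fail}
	2\exp(-c(M)\sqrt R)+C\exp(-cR/R_j).
\end{equation}
Taking $M=5$ and $R=R_{j+1}$ in Lemma \ref{lem:shield}, we close the induction if $Q$ and $j_0$ are large.

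Finally, \eqref{eq:fail} is negligible if $R_j\leq\sqrt R$, and $R_j$ grows like a fixed power of $2^j$.
Since a shield can be stopped at any earlier time, the lemma follows.
\end{proof}

\subsection{An almost linear range}
Layers hardly move, so their positions were decided at an earlier time, when the range of dependence was shorter than their present distance.
This gives a correlation bound.

\begin{lem}\label{lem:corr}
Assume \eqref{eq:loc} for some $\gamma\in(0,1)$, and fix $\gamma_1<\gamma$, $\alpha>0$ and $k\geq0$.
Let $n$ be large and $n^\alpha\leq s\leq n$.
Let $x_0,\dots,x_k\in[-n/2,n/2]$ be integers at mutual distance at least $s/2$.
Then the probability that every $x_i$ is within distance $3$ of a zero of $u^{n,+}(\cdot,t_n(s))$ is at most $s^{-\gamma_1(k+1)}$.
\end{lem}
\begin{proof}
Let $s_0=\lceil s^{(\gamma+\gamma_1)/2}\rceil$ and $t=t_n(s_0)$.
We disregard negligible events.
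By (R3) and (R2), the event in question implies $|v^{n,+}(y_i,t)|\leq1$ for some integers $y_i$ with $|y_i-x_i|\leq2w$.

Let $I(y)$ be the interval of radius $\lfloor s/5\rfloor$ centered at $y$, and let $E_y$ be the event $|v^{I(y),+}(y,t)|\leq2$.
By \eqref{eq:loc}, $|v^{n,+}(y,t)|\leq1$ implies $E_y$, and $E_y$ implies $|v^{n,+}(y,t)|\leq3$.
The probability of $E_y$ does not depend on $y$.
Averaging over $y$ and using (R1), we get $\PP(E_y)\leq C/s_0$.
The events $E_{y_i}$ are independent, so the total probability is at most $(Cw/s_0)^{k+1}$, up to a negligible term.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:loc}]
We show that \eqref{eq:loc} for $\gamma$ implies \eqref{eq:loc} for every $\gamma'<1/(2-\gamma)$.
This is enough, by Lemma \ref{lem:poly} and because $1/(2-\gamma)>\gamma$ for $\gamma<1$.

Choose $0<\gamma_2<\gamma_1<\gamma$ with $\gamma'(2-\gamma_2)<1$.
Fix $M$ and take $n=R$.
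Let $s_0=\lceil R^{\gamma_0}/2\rceil$ and $s_{i+1}=s_i+\lfloor s_i^{\gamma_2}\rfloor$, until $R^{\gamma'}$ is reached.

Let $s=s_i$.
Consider the event that $k+1$ consecutive zeros in $[-R/2,R/2]$ at time $t_R(s)$ have all their gaps below $s+2s^{\gamma_2}$.
By (R1) and Lemma \ref{lem:corr}, its probability is at most
\begin{equation*}
	CR\,(Cs^{\gamma_2})^k s^{-\gamma_1(k+1)}
\end{equation*}
plus a negligible term.
This is less than $R^{-M}$ for a suitable $k=k(M)$.
Outside this event, every subinterval of $[-R/2,R/2]$ of length $(2k+4)s$ contains a point at distance at least $s/2+s^{\gamma_2}$ from the zeros.
By (R2), such a point satisfies \eqref{eq:gate} for the pair of times $t_R(s_i)$, $t_R(s_{i+1})$.

We can therefore continue the shield of Lemma \ref{lem:poly}, stopped at time $t_R(s_0)$, by moving inward at most $C(M)s_i$ at step $i$.
The total length used is $O(R^{\gamma'(2-\gamma_2)})=o(R)$.
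Lemma \ref{lem:shield} gives $\mathcal E(R,R^{\gamma'})=O(R^{4-M})$, and $M$ is arbitrary.
\end{proof}

\section{Layer dynamics}\label{sec:layer}
\subsection{The reduced model}
A \emph{configuration} is a map $\sigma:\Z\to\{\pm1\}$, and a \emph{run} is a maximal interval of constant sign.
The site $x$ is a \emph{wall} if $\sigma(x-1)\neq\sigma(x)$, and an \emph{up wall} if moreover $\sigma(x)=1$.
\emph{Stage} $k=1,2,\dots$ consists of two \emph{steps}: first all negative runs of length at most $k$ are flipped, and then all positive ones.
We write $S_s\sigma$ for the result of the stages $k\leq s$.
In mathematical morphology, $S_s$ is known as an alternating sequential filter \cite{Ser}.

All runs of $S_s\sigma$ are longer than $s$, so a run flipped at stage $k$ has length exactly $k$.
Each step is an increasing map, and it only removes walls.
The two sites next to a surviving wall have never been flipped.

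\begin{lem}\label{lem:det}
Fix a number of steps.
The following statements hold, as well as their versions with left and right or the two signs exchanged.
\begin{itemize}
\item[(a)] If $\sigma=\sigma'$ on $[x,\infty)$ and $x$ is flipped in neither evolution, then the evolutions agree on $[x,\infty)$.
\item[(b)] Suppose that the up wall $x$ of $\sigma$ survives.
If $\sigma'\geq\sigma$ on $[x,\infty)$ and $\sigma'\leq\sigma$ on $(-\infty,x)$, then it also survives in $\sigma'$.
\end{itemize}
\end{lem}
\begin{proof}
Both follow by induction on the steps.
In (a), the run containing $x$ is never flipped, and the runs to its right coincide.
In (b), as long as $x$ is a wall of both configurations, a step acts separately and monotonically on the two half-lines.
Thus both inequalities persist, and they keep the wall in place.
\end{proof}

Let $\mathcal X_d$ be the set of walls $x$ of $\sigma$ that survive forever when $\sigma$ is replaced by the constant $\sigma(x)$ on $[x+d,\infty)$ and by the constant $\sigma(x-1)$ on $(-\infty,x-d)$.
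These points behave like local minima of a random walk; compare the honest indexations of \cite{VW}.
By (b),
\begin{equation}\label{eq:X}
	\text{every wall of }S_s\sigma\text{ belongs to }\mathcal X_d,\qquad d\leq s.
\end{equation}
Indeed, after stage $s$ the modified configuration has no room for a second wall.
Moreover, two up walls $x<x'$ in $\mathcal X_d$ satisfy $x'-x>d$.
Otherwise, by (b), both would survive forever in the configuration equal to $-1$, $\sigma$, $+1$ on $(-\infty,x)$, $[x,x')$, $[x',\infty)$, which is impossible.
The same is true for down walls.
Hence, for any stationary random configuration,
\begin{equation}\label{eq:Xdens}
	\PP(x\in\mathcal X_d)\leq2/d.
\end{equation}

\subsection{Reduction of the equation}
From now on $\ell=L(t)\to\infty$, and an event is \emph{likely} if its probability tends to one.
Set
\begin{equation*}
	s_1=\lceil\ell^{0.9}\rceil,\qquad r=\lceil\ell^{0.91}\rceil,\qquad n=\lceil\ell^{1.1}\rceil,\qquad\Delta=4\lceil\ell^{0.4}\rceil.
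\end{equation*}
With $I_k=[k-r,k+r]$, define
\begin{equation*}
	\sigma(k):=\operatorname{sign}\,(u^{I_k,+}+u^{I_k,-})(k,t_n(s_1)).
\end{equation*}
The sum is strictly increasing in $\xi_k$, so it is almost surely nonzero.
The configuration $\sigma$ is stationary, $-\sigma$ has the same law, and $\sigma(k)$ is an increasing function of the noise in $I_k$.

By Proposition \ref{prop:loc}, outside a negligible event, $\sigma(k)$ is the sign of $v^{n,\pm}(k,t_n(s_1))$ whenever $|k|\leq2n/3$ and $|v^{n,\pm}|\geq1/4$ at that point.
By (R1), the walls of $\sigma$ and the zeros of $u^{n,\pm}$ then correspond to each other within distance $2$.
Lemma \ref{lem:corr} with $\gamma_1=0.99$ gives
\begin{equation}\label{eq:dens}
	\PP(0\text{ is a wall of }\sigma)\leq\ell^{-0.89}.
\end{equation}
Since $n^2\Delta\ell^{-2.67}\to0$, it also shows that the following event is likely:
\begin{equation}\label{eq:noties}
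	|x-2y+y'|>\Delta\qquad\text{for all walls }x<y<y'\text{ of $\sigma$ in }[-n/2,n/2].
\end{equation}
For $s\geq8r$, \eqref{eq:X} and \eqref{eq:Xdens} with $d=\lfloor s/4\rfloor$ give
\begin{equation}\label{eq:two}
	\PP(x\text{ and }y\text{ are walls of }S_s\sigma)\leq C/s^2,\qquad x\neq y,
\end{equation}
because we may assume $|x-y|>s$, and then the events $x\in\mathcal X_d$ and $y\in\mathcal X_d$ are independent.

Let $\sigma^a$ be the configuration equal to $\sigma$ on $[a,\infty)$ and to $-\sigma(a)$ elsewhere.
We call $a$ \emph{right-stable} up to a given step if the wall $a$ of $\sigma^a$ survives until then.
By monotonicity and Lemma \ref{lem:det}(a), no change of $\sigma$ to the left of such a site affects the evolution on $[a,\infty)$.

\begin{lem}\label{lem:range}
There are $C,c>0$ such that, for $K\geq C$, $\theta>0$ and $s=\theta\ell$,
\begin{equation*}
	\limsup_{\ell\to\infty}\PP\bigl(\text{no site of $[0,Ks]$ is right-stable up to stage $s$}\bigr)\leq(C/K)^{cK}.
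\end{equation*}
Consequently, outside an event of probability $2(C/K)^{cK}+o(1)$, the restriction of $S_s\sigma$ to a given interval is unaffected by any change of $\sigma$ at distance greater than $Ks$ from it.
\end{lem}
\begin{proof}
Set $a_0=0$.
If the wall $a_{i-1}$ of $\sigma^{a_{i-1}}$ is removed at a stage $n_i\leq s$, set $a_i=a_{i-1}+n_i$.
Just before that step, $a_i$ is a wall of the evolution of $\sigma^{a_{i-1}}$.
By Lemma \ref{lem:det}(b), $a_i$ is right-stable until then.
It is also right-stable through that step, which flips runs of the opposite sign.
Thus $n_1\leq n_2\leq\cdots$, each value occurs at most twice, and the chain ends at a site that is right-stable up to stage $s$.
By \eqref{eq:X}, $a_i\in\mathcal X_d$ for $d<n_i$.

Put the points $a_i\leq Ks$, $i\geq1$, in class $j$ when $2^j\leq n_i<2^{j+1}$.
Suppose $2^j\geq8r$, and take $d=2^j/4$.
If class $j$ has more than $k$ points, then $k\leq2^{j+1}$, and there are $k+1$ points of $\mathcal X_d$ with nondecreasing gaps in $[2^j,2^{j+1})$.
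By independence and \eqref{eq:Xdens}, this has probability at most
\begin{equation*}
	(Ks+1)\Bigl(\frac8{2^j}\Bigr)^{k+1}\binom{2^j+k}{k}\leq\frac{CKs}{2^j}\Bigl(\frac Ck\Bigr)^k.
\end{equation*}
Take $k=k_j:=\lceil K(s/2^j)^{1/2}/20\rceil$.
These probabilities add up to at most $(C/K)^{cK}$, and $\sum_{2^j\leq s}k_j2^{j+1}\leq Ks/2$.

If $2^j<8r$, we keep only every $\lceil8r/2^j\rceil$-th point of class $j$.
These are walls of $\sigma$ with nondecreasing gaps in $[8r,32r]$.
By \eqref{eq:dens}, the probability that there are more than $k=\lceil\ell^{0.03}\rceil$ of them is at most
\begin{equation*}
	(Ks+1)\,\ell^{-0.89k}\binom{32r+k}k\leq(Ks+1)(C\ell^{-0.01})^k.
\end{equation*}
So it is likely that all these classes together cover a length $O(rk\log\ell)=o(\ell)$.

Outside the above events, the part of the chain in $[0,Ks]$ has length less than $(K-1)s$, so the chain ends there.
The last assertion follows by applying the same argument to both sides of the interval.
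\end{proof}

\begin{prop}\label{prop:red}
Fix $K,\theta>0$.
The following events are likely.
\begin{itemize}
\item[(i)] $S_{\theta\ell}(-\sigma)=-S_{\theta\ell}\sigma$ on $[-K\ell,K\ell]$.
\item[(ii)] At every $x\in[-K\ell,K\ell]$ at distance at least $\Delta$ from the walls of $S_\ell\sigma$,
\begin{equation*}
	S_\ell\sigma(\lfloor x\rfloor)\,v(x,T(\ell))\geq\log\ell.
\end{equation*}
Moreover, $u(\cdot,T(\ell))$ has exactly one zero within distance $\Delta$ of each wall in $[-K\ell,K\ell]$.
\end{itemize}
\end{prop}
\begin{proof}
We work on the event where \eqref{eq:noties}, (R1)-(R3) and the correspondence between walls and zeros hold.
Let $\tau$ be equal to $+1$ on the positive runs of $\sigma$ with both walls in $[-n/2,n/2]$, and to $-1$ elsewhere.
Since $\sigma$ has range $2r\ll n$, it is likely that $\tau=\sigma$ on $[-n/4,n/4]$.
By Lemma \ref{lem:range}, for any given $s$ comparable to $\ell$ it is likely that $S_s(\pm\tau)=S_s(\pm\sigma)$ on $[-n/8,n/8]$.

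By \eqref{eq:noties}, adjacent runs in the evolution of $\tau$ never have the same finite length.
So the order of the two steps of a stage is irrelevant, and $S_s(-\tau)=-S_s\tau$.
This proves (i).

Let $I$ be a positive run appearing in the evolution of $\tau$.
Let $j\leq C\ell^{0.2}$ be the number of positive runs of $\tau$ that it contains, and let $\beta$ be the stage at which it is created.
For the runs of $\tau$ itself we put $\beta=s_1-\Delta/2$, which precedes every stage at which a flip occurs.
Let $I^\circ$ be the real interval obtained by removing the length $2j\log\ell=o(\Delta)$ from both ends of $I$.
We claim that
\begin{equation}\label{eq:track}
	v^{n,-}\geq\log\ell\quad\text{on }I^\circ\qquad\text{for }\ t_n(\beta+\Delta/2)\leq t\leq T(|I|-\Delta/4).
\end{equation}
It is enough to show that, at time $t_*=t_n(\beta+\Delta/2)$, $v^{n,-}$ is positive within distance $2\log\ell-2$ of $I^\circ$.
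Indeed, (R2) and Lemma \ref{lem:persist} then give \eqref{eq:track}.

For a run of $\tau$ this is the correspondence between walls and zeros.
Otherwise, $I$ is the union of earlier positive runs $I_i$ and of negative runs of length $\beta$ between them.
By \eqref{eq:noties}, $|I_i|>\beta+\Delta$.
Hence, by induction, \eqref{eq:track} applies to each $I_i$ at time $t_*$.
The gaps between the intervals $I_i^\circ$ have length $\beta+o(\Delta)<\beta+\Delta/2-w$, so by (R1) they contain no zeros.
This proves the claim.

Since $v\geq v^{n,-}$, the bound \eqref{eq:track} holds for $v$.
The same argument applied to $-\xi$ gives the corresponding bound on the negative runs.
By \eqref{eq:two}, it is likely that all runs of $S_{\ell-\Delta}\sigma$ that meet $[-2K\ell,2K\ell]$ are longer than $\ell+\Delta$.
Then $S_{\ell-\Delta}\sigma=S_\ell\sigma$ on this interval.
Therefore the inequality in (ii) holds at all times between $t'=t_n(\lfloor\ell\rfloor-\Delta/2)$ and $T(\ell)$.

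At time $t'$, Proposition \ref{prop:loc} and interpolation give, outside a negligible event,
\begin{equation}\label{eq:C1}
	|u-u^{n,+}|+|u_x-u_x^{n,+}|\leq Cn^{-1/2}\qquad\text{on }[-n/8,n/8].
\end{equation}
By (R1), $u(\cdot,t')$ has exactly one zero within distance $\Delta$ of each wall.
Sturm's theorem extends this to the time $T(\ell)$.
\end{proof}

\subsection{Identification of the limit}
\begin{prop}\label{prop:limit}
As $\ell\to\infty$, the function $y\mapsto S_\ell\sigma(\lfloor\ell y\rfloor)$ converges in law to $\Sigma_*$ in $L^1_{\rm loc}(\R)$.
\end{prop}
\begin{proof}
The $\pm1$-valued functions whose jumps are at least $\theta$ apart form a compact subset of $L^1_{\rm loc}$, on which the set of jumps depends continuously on the function.
Along a subsequence, the functions $S_{\theta\ell}\sigma(\lfloor\ell y\rfloor)$ therefore converge jointly in law to limits $\Sigma_\theta$, for all rational $\theta>0$.
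These limits are jointly stationary, and each of them has a symmetric law by Proposition \ref{prop:red}(i).
We must show that $\Sigma_1$ has the law of $\Sigma_*$.

\emph{Step 1: tails.}
Let $s=\theta\ell$.
Take $k$ sites spaced $\lceil3ks\rceil$ apart, and compute $S_s$ at each of them after replacing $\sigma$ by $-1$ beyond the distance $ks$.
The $k$ values are independent.
By Lemma \ref{lem:range}, each equals the true value outside an event of probability $2(C/k)^{ck}+o(1)$.
In particular, for $k$ large each takes either sign with probability at most $2/3$.
It follows that, uniformly in $\theta$,
\begin{equation}\label{eq:tail}
	\PP\bigl(\Sigma_\theta\text{ is constant on }[0,x]\bigr)\leq C\exp\bigl(-c\sqrt{x/\theta}\bigr).
\end{equation}

\emph{Step 2: a half-line forgets its edge.}
Let $\sigma'$ and $\sigma''$ be equal to $\sigma$ on $(-\infty,0)$ and $(-\infty,-3r)$, respectively, and to $+1$ elsewhere.
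We claim that there is a likely event, depending only on $(\xi_k)_{k<-2r}$, on which
\begin{equation}\label{eq:forget}
	S_s\sigma'=S_s\sigma''.
\end{equation}
Let $d_i=20^{-i}s$ for $i\geq1$, and let $K$ be a large constant.
Let $\tau_i$ be equal to $\sigma$ on $[-1.1d_i,-0.1d_i]$ and to $-1$ elsewhere.
Let $B_i$ be the event that $S_{d_i/K}\tau_i=1$ on $J_i:=[-0.9d_i,-0.3d_i]$.

The walls of $S_{d_i/K}\sigma$ have density at most $K/d_i$.
So this configuration equals $1$ on a given interval of length $d_i/(4K)$ with probability at least $\frac12-\frac14-o(1)\geq\frac15$.
By Harris' inequality and Lemma \ref{lem:range},
\begin{equation*}
	\liminf_{\ell\to\infty}\PP(B_i)\geq5^{-3K}-2(5C/K)^{cK/5}>0
\end{equation*}
if $K$ is large, uniformly in $i$.
Any fixed number of the events $B_i$ are independent for large $\ell$.
Hence the union of the $B_i$ over $i\leq i_\ell$ is likely, if $i_\ell\to\infty$ slowly enough.

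Suppose that $B_i$ occurs, and let $y$ be the left wall of the run of $S_{d_i/K}\tau_i$ that contains $J_i$.
Since $\sigma',\sigma''\geq\tau_i$, in both evolutions $y$ is not flipped up to stage $d_i/K$, and at that stage $[y,-0.3d_i]$ is positive.
This interval remains positive through stage $d_i/2$.
By then no negative run is left in $(-0.3d_i,0)$, so $[y,\infty)$ is positive from that stage on.
By Lemma \ref{lem:det}(a), the evolutions also agree on $(-\infty,y]$.
This proves \eqref{eq:forget}.

\emph{Step 3: the lengths are independent.}
We use a factorization modeled on the Wiener--Hopf decomposition of a random walk \cite{GP}.
Let $-U$ be the last up wall of $S_s\sigma$ in $(-\infty,0]$; its existence is likely by Step 1.
Let $Y$ be the last positive site of $\sigma$ in $(-\infty,0]$ that is right-stable up to stage $s$.
By Lemma \ref{lem:det}(b), $-U\leq Y$.
Since $S_s\sigma(Y)=1$, the site $Y$ lies in the run that starts at $-U$.

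The event $\{Y=x\}$ depends only on $(\xi_k)_{k\geq x-r}$, and on this event so does the restriction of $S_s\sigma$ to $[x,\infty)$.
By Lemma \ref{lem:det}(a), the restriction to $(-\infty,x]$ is that of $S_s\sigma'$, where $\sigma'$ is defined as in Step 2 with the origin moved to $x$.
By \eqref{eq:forget}, with conditional probability $1-o(1)$ it is that of $S_s\sigma''$.
The latter is independent of $(\xi_k)_{k\geq x-r}$, and its law seen from $x$ does not depend on $x$.

Let $\Phi$ be a bounded continuous function of finitely many rescaled lengths of runs to the left of $-U$.
Let $\Psi$ be a bounded continuous function of the rescaled positions of finitely many walls to the right of $-U$.
Writing $U=|Y|+(Y+U)$, we conclude that, for $\lambda>0$,
\begin{equation*}
	\EE\bigl[e^{-\lambda U/\ell}\,\Phi\,\Psi\bigr]=a_\ell(\Phi)\,b_\ell(\Psi)+o(1)
\end{equation*}
for some bounded quantities $a_\ell(\Phi)$ and $b_\ell(\Psi)$.
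Therefore the corresponding expectation $H_\lambda(\Phi,\Psi)$ for $\Sigma_\theta$ satisfies
\begin{equation*}
	H_\lambda(\Phi,\Psi)\,H_\lambda(1,1)=H_\lambda(\Phi,1)\,H_\lambda(1,\Psi).
\end{equation*}
By \eqref{eq:palm}, applied to the up walls, $\lambda H_\lambda(\Phi,\Psi)\to\kappa\,\EE^0[\Phi\Psi]$ as $\lambda\to\infty$.
Thus, seen from a typical up wall, the lengths on the left are independent of those on the right.

Shifting this sequence of lengths by one place gives the sequence seen from a typical down wall, which has the same law by symmetry.
A stationary sequence whose past is independent of its future is i.i.d.
So the walls of $\Sigma_\theta$ form a stationary renewal process.
We denote its spacing law by $\rho_\theta$, the Laplace transform of $\rho_\theta$ by $\hat\rho_\theta(\lambda)$, and its mean by $\bar l_\theta$.

Integrating \eqref{eq:tail} in $x$, we find $\int l^2\,d\rho_\theta\leq C\theta\,\bar l_\theta$.
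Hence
\begin{equation}\label{eq:moments}
	\bar l_\theta\leq C\theta,\qquad1-\hat\rho_\theta(\lambda)=\lambda\bar l_\theta\bigl(1+O(\lambda\theta)\bigr).
\end{equation}
By \eqref{eq:two} and \eqref{eq:moments}, $\rho_\theta$ has a density bounded by $C/\theta$.

\emph{Step 4: the law of the lengths.}
Here we follow the linearization of the reduced model in \cite{CP92,GM}.
Let $h>0$ be small and rational.
Call a domain of $\Sigma_\theta$ short if its length is below $\theta+h$, and long otherwise.
Set
\begin{equation*}
	\mu(\lambda):=\int_\theta^{\theta+h}e^{-\lambda l}\,d\rho_\theta=e^{-\lambda\theta}\mu(0)+O(h^2),\qquad\mu(0)\leq Ch/\theta.
\end{equation*}
In passing from $\Sigma_\theta$ to $\Sigma_{\theta+h}$, no wall is created, long domains keep their sign, and no short domain remains.
So a long domain with long neighbors is unchanged, and a short domain between long ones merges with them.
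Situations with two short domains within a bounded number of places have frequency $O(h^2)$.
Counting the domains per unit length with the weight $e^{-\lambda l}$, we get
\begin{equation*}
	\frac{\hat\rho_{\theta+h}}{\bar l_{\theta+h}}=\frac1{\bar l_\theta}\Bigl[(1-2\mu(0))\hat\rho_\theta-\mu+\mu\hat\rho_\theta^2+O(h^2)\Bigr],
\end{equation*}
locally uniformly in $\theta>0$.
Dividing by the same identity at $\lambda=0$ gives $\hat\rho_{\theta+h}=\hat\rho_\theta-\mu(1-\hat\rho_\theta^2)+O(h^2)$.
For $\lambda>0$, this means
\begin{equation*}
	\operatorname{artanh}\hat\rho_{\theta}(\lambda)-\operatorname{artanh}\hat\rho_{\theta+h}(\lambda)=e^{-\lambda\theta}\mu(0)+O(h^2).
\end{equation*}
We sum over a partition of mesh $h\to0$ and use $\hat\rho_\theta\leq e^{-\lambda\theta}$.
This gives a function $0\leq m(l)\leq C/l$, independent of $\lambda$ and $\theta$, such that
\begin{equation}\label{eq:artanh}
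	2\operatorname{artanh}\hat\rho_\theta(\lambda)=\int_\theta^\infty e^{-\lambda l}m(l)\,dl.
\end{equation}
By \eqref{eq:moments}, the left hand side is $\log(2/(\lambda\bar l_\theta))+o(1)$ as $\theta\to0$.
Subtracting the case $\lambda=1$, we obtain
\begin{equation*}
	\int_0^\infty(e^{-\lambda l}-e^{-l})\,m(l)\,dl=-\log\lambda.
\end{equation*}
Differentiation gives $\int_0^\infty e^{-\lambda l}\,l\,m(l)\,dl=1/\lambda$, that is, $m(l)=1/l$.
Now \eqref{eq:artanh} at $\theta=1$ is \eqref{eq:rho}.
By symmetry, the sign of $\Sigma_1$ is fair and independent of its walls, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) follows from Propositions \ref{prop:red} and \ref{prop:limit}, since a fixed point is almost surely not in $Z_*$.

For (ii), recall that the mean energy density is nonincreasing in time.
It is therefore enough to consider the times $t=t_n(s)$ with $s$ an integer and $n=\lceil s^{1.1}\rceil$.
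The energy density is bounded, so negligible events do not matter.
Fix $K$.
By (R1), the energy of $u^{n,+}$ in $[0,Ks]$ is
\begin{equation*}
	\Bigl(\int_\R q'(y)^2\,dy+o(1)\Bigr)\mathcal N+O(1)=\Bigl(\frac{2A}3+o(1)\Bigr)\mathcal N+O(1),
\end{equation*}
where $\mathcal N\leq2K+1$ is its number of zeros there, and the term $O(1)$ comes from the end points and does not depend on $K$.

The estimate \eqref{eq:C1} holds at time $t$, and $s/n\to0$.
So the energy of $u$ in $[0,Ks]$ differs from that of $u^{n,+}$ by $o(1)$, and its number of zeros differs from $\mathcal N$ by at most $2$.
By part (i), $\EE\,\mathcal N=K/(2e^{\gamma_E})+O(1)$.
Dividing by $Ks$, and letting first $s$ and then $K$ tend to infinity, we find that the mean energy density is $A(1+o(1))/(3e^{\gamma_E}s)$.
Since $s=L(t)+O(1)$, this is \eqref{eq:energy}.
\end{proof}

\end{document}
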